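\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\I}{\mathds{1}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\betac}{\beta_{\mathrm c}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\uvec}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bG}{\boldsymbol{\Gamma}}
\newcommand{\cone}{\mathcal{Y}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfg}{\mathsf{g}}

\theoremstyle{plain}
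\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\title[Asymptotics of correlations in the Potts model]{Asymptotics of correlations in the Potts model: symmetry classes and bound states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Local functions of the $q$-state Potts model split into classes indexed by the partitions of $q$. For finite-range ferromagnetic interactions on $\Z^d$, all $\beta<\betac$ and all directions, we determine the sharp asymptotics of covariances in every nontrivial class. The first row of the partition fixes the exponential rate. The other rows fix the prefactor, through an exclusion principle. In the trivial class, we show that the rate $2\xi$ of the Ising model can fail as soon as $q\geq3$.
\end{abstract}

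\maketitle

\section{Introduction and results}

Fix integers $d\geq2$ and $q\geq2$. The Potts model has spins $\sigma_x\in[q]=\{1,\dots,q\}$, $x\in\Z^d$, and formal Hamiltonian
\[
-\sum_{\{x,y\}\subset\Z^d}J_{y-x}\,\I_{\sigma_x=\sigma_y}.
\]
We work under the assumptions of~\cite{OV19}:
\begin{itemize}
\item $J$ is nonnegative and has finite support;
\item $J$ is invariant under the reflection of each coordinate;
\item $J_x>0$ when $|x|=1$.
\end{itemize}
Throughout, $0<\beta<\betac$ and $\mu_\beta$ is the unique Gibbs measure. By~\cite{DRT19}, the inverse correlation length
\[
\xi(\uvec)=-\lim_{n\to\infty}\frac1n\log\Bigl(\mu_\beta(\sigma_0=\sigma_{[n\uvec]})-\frac1q\Bigr)
\]
is positive for each unit vector $\uvec$. It extends to a norm on $\R^d$.

We study $\cov_\beta(f,\theta_{[n\uvec]}g)$ for large $n$, where $f,g$ are real local functions and $\theta_x$ is the translation by $x$. When $q=2$, the answer depends on parity. Products of an odd number of spins decay at rate $\xi$ with the Ornstein--Zernike (OZ) prefactor $n^{-(d-1)/2}$~\cite{CIV04}. For products of an even number of spins, Ott and Velenik~\cite{OV19} proved that the rate is $2\xi$ and that the prefactor has order $n^{-2}$, $(n\log n)^{-2}$ or $n^{-(d-1)}$, according to whether $d=2$, $d=3$ or $d\geq4$. This is the behavior predicted by Polyakov~\cite{P69}, while Camp and Fisher~\cite{CF71} had predicted $n^{-d}$.

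Two of the problems raised in~\cite{OV19} concern larger symmetry groups. The first is to find the classes of functions that replace the odd and even ones. The second is to derive the rate $2\xi$ from the random-cluster representation, with a view to the Potts model. We address both.

The symmetric group $\Sym_q$ acts on local functions by permuting the colors. For a partition $\lambda=(\lambda_1\geq\lambda_2\geq\cdots)$ of $q$, let $\calL_\lambda$ be the isotypic component of the irreducible representation $S^\lambda$. The space of local functions is the direct sum of the $\calL_\lambda$, and functions in different components are uncorrelated. We may therefore assume that $f,g\in\calL_\lambda$. We call their correlation \emph{neutral} if $\lambda=(q)$, and \emph{charged} otherwise.

\subsection*{Charged correlations}
Let $\lambda\neq(q)$ and set
\[
k=q-\lambda_1,\qquad \bar\lambda=(\lambda_2,\lambda_3,\dots).
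\]
Then $\bar\lambda$ is a partition of $k$. The group $\Sym_k$ acts on real polynomials in $y_1,\dots,y_k\in\R^{d-1}$ by permuting the variables. For $d\geq3$, let $N(\lambda)$ be the lowest degree in which $S^{\bar\lambda}$ occurs. For $d=3$, let also
\begin{equation}\label{eq:kappa}
\kappa(\lambda)=\min_Q\ \frac{\sum_{i<i'}\E[Q(G)^2\mid G_i=G_{i'}]}{\E[Q(G)^2]}.
\end{equation}
Here $G=(G_1,\dots,G_k)$ is a standard Gaussian vector in $(\R^2)^k$, and $Q$ ranges over the nonzero polynomials of degree $N(\lambda)$ in the $\bar\lambda$-isotypic component. Our main theorem reads as follows.

\begin{theorem}\label{thm:main}
Let $d\geq2$, $q\geq2$ and $\beta<\betac$. Let $\uvec$ be a unit vector and let $\lambda\neq(q)$. There is a nonzero bilinear form $\mathcal B$ on $\calL_\lambda$, of finite rank, such that, for all $f,g\in\calL_\lambda$,
\[
\cov_\beta(f,\theta_{[n\uvec]}g)=\frac{\mathcal B(f,g)+o(1)}{\Xi_\lambda(n)}\,e^{-k\xi([n\uvec])}
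\]
as $n\to\infty$, with
\[
\Xi_\lambda(n)=\begin{cases}
n^{k^2/2}&\text{when }d=2,\\
n^{k+N(\lambda)}(\log n)^{2\kappa(\lambda)}&\text{when }d=3,\\
n^{k(d-1)/2+N(\lambda)}&\text{when }d\geq4.
\end{cases}
\]
\end{theorem}

The table gives $\Xi_\lambda(n)$ in some cases where the relevant polynomials are constant or linear.
\[
\begin{array}{c|c|ccc}
\lambda&\text{rate}&d=2&d=3&d\geq4\\\hline
(q-1,1)&\xi&n^{1/2}&n&n^{(d-1)/2}\\
(q-2,2)&2\xi&n^2&(n\log n)^2&n^{d-1}\\
(q-2,1,1)&2\xi&n^2&n^3&n^d\\
(q-k,k)&k\xi&n^{k^2/2}&n^k(\log n)^{k(k-1)}&n^{k(d-1)/2}\\
(q-k,k-1,1)&k\xi&n^{k^2/2}&n^{k+1}(\log n)^{k(k-2)}&n^{k(d-1)/2+1}
\end{array}
\]
Thus the law of Polyakov and the law of Camp and Fisher both occur in the Potts model, in different classes.

The first line is in essence the OZ theorem of Campanino, Ioffe and Velenik~\cite{CIV08}. For $k\geq2$, the closest nonperturbative results that we know, besides~\cite{OV19}, are planar. Campanino, Ioffe and Louidor~\cite{CIL10} obtained sharp asymptotics for finite connections in Bernoulli percolation, which involve two long dual strands. D'Alimonte~\cite{DA24} estimated, up to constants, the probability of $k$ disjoint long clusters in the planar random-cluster model. Both works deal with probabilities, so the cancellations that produce $N(\lambda)$ do not arise there.

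Representations of the color group were related to connectivities by Borgs and Chayes~\cite{BC96}. The link between Young diagrams and exchanges of clusters is known in the physics of the critical model~\cite{CJV17}. The value $\kappa=\binom k2$, obtained for $\bar\lambda=(k)$, is the non-collision exponent of planar random walks~\cite{CK03,LTZ18}.

\begin{remark}
The integrality of $q$ is used only to pass from spins to clusters. The rest of the proof applies, for every real $q\geq1$, to probabilities of $k$ distinct long clusters, summed over the pairings of their endpoints against matrix coefficients of an irreducible representation of $\Sym_k$.
\end{remark}

\subsection*{Neutral correlations}
The class $\calL_{(q)}$ contains the energies $\I_{\sigma_x=\sigma_y}$. For $q=2$, it consists of the even functions, and the rate is $2\xi$ for every interaction. This is special to the Ising model.

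\begin{theorem}\label{thm:neutral}
Let $q\geq3$ and $d\geq2$. There exist couplings $J$ as above, $\beta<\betac$, $c>0$ and a finite linear combination $f$ of the functions $\I_{\sigma_x=\sigma_y}$ such that
\[
\cov_\beta(f,\theta_{ne_1}f)\geq c\,e^{-(2\xi(e_1)-c)n}\qquad\text{for all }n\geq0.
\]
When $q\geq7$, one can take anisotropic nearest-neighbor couplings.
\end{theorem}

In the language of transfer matrices, two particles form a bound state. Such states are predicted in the planar scaling limit when $3<q\leq4$~\cite{CZ92}. They were found at high temperature, for spin distributions violating the Gaussian inequality, in~\cite{SO00}.

\subsection*{Heuristics and scheme of the proof}
In the random-cluster representation, $f$ and $\theta_{[n\uvec]}g$ communicate through the colors of the clusters that meet both supports. A function of fewer than $k$ colors has no component of type $\lambda$. Hence $k$ long clusters are needed, and the rate is $k\xi$. With exactly $k$ clusters, the amplitude transforms according to $\bar\lambda$ when the clusters are exchanged.

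By the OZ theory, each cluster resembles a directed walk with $d-1$ transverse dimensions. The amplitude therefore follows, approximately, the heat equation on $(\R^{d-1})^k$. Its moments of degree less than $N(\lambda)$ vanish, which costs a factor $n^{-N(\lambda)/2}$ at each end. Moreover, the clusters must avoid each other. On large scales, this constraint is a Dirichlet condition when $d=2$ and disappears when $d\geq4$. When $d=3$, it acts at scale $t$ as a contact repulsion of strength $1/\log t$, and first-order perturbation theory gives~\eqref{eq:kappa}.

There are two difficulties. First, the answer may be smaller by a power of $n$ than each of the probabilities involved, so bounds up to constants do not suffice. Second, distinct clusters attract each other, and the corresponding weight is unbounded.

We deal with the first by following the \emph{signed} amplitude over dyadic scales. It satisfies a linear recursion up to superpolynomially small errors, and this recursion is a summable perturbation of a Brownian one. We deal with the second by domination: increasing events are less likely for distinct clusters than for independent ones, and a close encounter is an increasing event. The use of strong approximation is inspired by~\cite{DW15}, and the analysis of the recursion is a discrete version of Levinson's theorem.

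For Theorem~\ref{thm:neutral}, we couple weakly a family of one-dimensional chains whose magnetization has a positive fourth cumulant.

\subsection*{Open problems}
\subsubsection*{The neutral class.} We do not determine the neutral rate or prefactor for a general interaction. In particular, we do not decide when bound states exist in the isotropic nearest-neighbor model.

\subsubsection*{Degenerate pairs.} When $\mathcal B(f,g)=0$, Theorem~\ref{thm:main} is only an upper bound. The next terms should involve the other eigenvalues of the form in~\eqref{eq:kappa} and polynomials of higher degree.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Notations, conventions}
\begin{itemize}
\item $c,C$ are positive constants that may change at each occurrence.
\item We assume, as we may, that $u_1\geq|u_i|$ for all $i$. The first coordinate $x^\parallel$ of a vertex $x$ is called its \emph{time}. We set $D=d-1$.
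\item We write $\mathsf x_n=[n\uvec]$ and $h=\nabla\xi(\uvec)$. The norm $\xi$ is smooth away from $0$~\cite{CIV08}, so that $\xi(\mathsf x_n)=h\cdot\mathsf x_n+o(1)$.
\item The letters $\bx,\by,\bz$ denote $k$-tuples of vertices.
\item $\sfg_s$ is the centered Gaussian density with covariance $s\,\mathrm{Id}$, in the dimension given by the context.
\item $t_j=2^j$. A quantity is \emph{negligible} if it is $O(t_j^{-K})$ for every $K$.
\end{itemize}

\subsection{The graphical representation}
Let $\phi$ be the random-cluster measure with cluster weight $q$ and edge weights $v_e=e^{\beta J_e}-1$. Coloring its clusters independently and uniformly produces $\mu_\beta$. We use the FKG inequality, the domain Markov property and finite energy without comment~\cite{G06}. The diameter of a cluster has exponential tails~\cite{DRT19}.

We also use the following standard coupling. For edge sets $F\subset F'$,
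\begin{equation}\label{eq:coupling}
\phi(\cdot\mid F'\text{ closed})\preceq\phi(\cdot\mid F\text{ closed})\preceq\phi,
\end{equation}
and the first two measures can be coupled so as to agree outside the clusters of the larger configuration that touch $F'\setminus F$.

\subsubsection{Weights of clusters}
Let $\Gamma$ be a finite connected subgraph with $|\Gamma|$ vertices, and let $\bar\Gamma$ be the set of edges with an endpoint in $\Gamma$. Put $\Psi(F)=\log\phi(F\text{ closed})$. The probability that $\Gamma$ is a cluster equals
\begin{equation}\label{eq:weight}
\phi(\Gamma)=e^{\Psi(\bar\Gamma)}\,q^{1-|\Gamma|}\prod_{e\in\Gamma}v_e.
\end{equation}
Similarly, the components of $\bG=(\Gamma_1,\dots,\Gamma_k)$ are distinct clusters with probability $W(\bG)\prod_i\phi(\Gamma_i)$, where
\[
W(\bG)=\I_{\{\Gamma_1,\dots,\Gamma_k\text{ are vertex-disjoint}\}}\exp\Bigl(\Psi\Bigl(\bigcup_i\bar\Gamma_i\Bigr)-\sum_i\Psi(\bar\Gamma_i)\Bigr).
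\]
Let $\cone=\{x:x^\parallel\geq\delta|x|\}$, with $\delta>0$ given by Section~\ref{sec:OZ}. If $\Gamma'\subset z-\cone$ and $\Gamma''\subset z+\cone$ both contain $z$, we call their union $\Gamma'\circ\Gamma''$ their concatenation at $z$. For a small constant $c_1>0$, set
\[
I(\bG)=\sum_{i\neq i'}\sum_{x\in\Gamma_i}e^{-c_1\,\mathrm{dist}(x,\Gamma_{i'})}.
\]

\begin{lemma}\label{lem:W}
\begin{enumerate}
\item[(a)] If the $\Gamma_i$ are disjoint, then $1\leq W(\bG)\leq e^{CI(\bG)}$.
\item[(b)] $c\,\phi(\Gamma')\phi(\Gamma'')\leq\phi(\Gamma'\circ\Gamma'')\leq C\phi(\Gamma')\phi(\Gamma'')$.
\item[(c)] Let $\Gamma_i=\Gamma_i'\circ\Gamma_i''$ be concatenations at points $z_i$ that have the same time and mutual distances at least $r$. Then, for large $r$,
\[
W(\bG)=W(\bG')W(\bG'')\bigl(1+O(e^{-cr})\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\psi(e|F)=\log\phi(e\text{ closed}\mid F\text{ closed})$. By~\eqref{eq:coupling} and finite energy,
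\begin{equation}\label{eq:mix}
|\psi(e|F\cup F')-\psi(e|F)|\leq Ce^{-c\,\mathrm{dist}(e,F')}.
\end{equation}
Fix a total order on the edges. Then
\begin{equation}\label{eq:telescope}
\Psi(F\cup F')-\Psi(F)-\Psi(F')=\sum_{e\in F}\bigl[\psi(e|F_{<e}\cup F')-\psi(e|F_{<e})\bigr].
\end{equation}
This gives the upper bound in (a). The lower bound is the FKG inequality. The sum~\eqref{eq:telescope} is bounded for $F=\bar\Gamma'$ and $F'=\bar\Gamma''$, since these sets lie within a bounded distance of opposite cones. With~\eqref{eq:weight}, this proves (b).

In (c), the disjointness constraint factorizes exactly. We must compare~\eqref{eq:telescope} for the pair $(\bigcup_i\bar\Gamma_i',\bigcup_i\bar\Gamma_i'')$ with the sum over $i$ of~\eqref{eq:telescope} for $(\bar\Gamma_i',\bar\Gamma_i'')$. Let $\delta'>0$ be small. Edges at distance at least $\delta'r$ from the hyperplane $\{x^\parallel=z_1^\parallel\}$ contribute $O(e^{-cr})$ to both. Each of the $O(r^d)$ other edges belongs to a single $\bar\Gamma_i'$ and lies at distance at least $\delta'r$ from the other clusters. By~\eqref{eq:mix}, its two contributions differ by $O(e^{-cr})$.
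\end{proof}

We call a function of several clusters \emph{increasing} if it is nondecreasing in each of them for inclusion. Let $\Gamma_x$ denote the cluster of $x$.

\begin{lemma}\label{lem:dom}
If $\Phi\geq0$ is increasing, then
\[
\phi\bigl[\Phi(\Gamma_{x_1},\dots,\Gamma_{x_m});\ \text{these clusters are distinct}\bigr]\leq\phi^{\otimes m}[\Phi],
\]
where, on the right, $\Gamma_{x_i}$ is taken in the $i$th independent copy.
\end{lemma}

\begin{proof}
Condition on the first $m-1$ clusters. If they do not contain $x_m$, then $\Gamma_{x_m}$ is dominated by an independent copy, by~\eqref{eq:coupling}. Averaging over that copy leaves an increasing function of $m-1$ clusters, and we iterate.
\end{proof}

\subsubsection{From covariances to clusters}
Let $E$ be the $\lambda$-isotypic component of $L^2([q]^k)$ for the action of $\Sym_q$, where $[q]^k$ carries the uniform probability. The group $\Sym_k$ acts on $E$ by permuting coordinates.

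\begin{lemma}\label{lem:rep}
$S^\lambda$ does not occur in $L^2([q]^m)$ for $m<k$. As a representation of $\Sym_k$, the space $E$ is a nonzero multiple of $S^{\bar\lambda}$.
\end{lemma}

\begin{proof}
Each $\Sym_q$-orbit in $[q]^m$ is isomorphic to the set of injective $m'$-tuples, for some $m'\leq m$. Under $\Sym_q\times\Sym_{m'}$, the functions on this set decompose as
\[
\bigoplus_{\alpha\vdash m'}\mathrm{Ind}_{\Sym_{q-m'}\times\Sym_{m'}}^{\Sym_q}(1\otimes S^\alpha)\otimes S^\alpha.
\]
By Pieri's rule, $S^\lambda$ occurs in the term $\alpha$ if and only if $\lambda/\alpha$ is a horizontal strip with $q-m'$ boxes. This requires $q-m'\leq\lambda_1$. In the case of equality, it holds exactly for $\alpha=\bar\lambda$.
\end{proof}

Let $A$ and $B$ be finite sets containing the supports of $f$ and $g$. For $\bx\in A^k$ and disjoint $\Gamma_i\ni x_i$, define a function of $(a_1,\dots,a_k)\in[q]^k$ by
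\[
F_\bx(\bG)=\E\bigl[f\bigm|\text{each }\Gamma_i\text{ is a cluster of color }a_i\bigr]\prod_ie^{h\cdot x_i}\I_{x_i=\min(\Gamma_i\cap A)},
\]
where the minimum is lexicographic. Conditional expectation commutes with $\Sym_q$, so $F_\bx(\bG)\in E$. Moreover, $F_\bx$ is bounded and
\begin{equation}\label{eq:equiv}
F_{\pi\bx}(\pi\bG)=\pi F_\bx(\bG)\qquad(\pi\in\Sym_k).
\end{equation}
By~\eqref{eq:coupling}, if $\bG$ and $\bG'$ agree within distance $m$ of $A$, then
\begin{equation}\label{eq:local}
|F_\bx(\bG)-F_\bx(\bG')|\leq Ce^{-cm}.
\end{equation}
For $\by\in(B+\mathsf x_n)^k$, define $G_\by$ from $\theta_{\mathsf x_n}g$ in the same way, with the factors $e^{-h\cdot(y_i-\mathsf x_n)}$. Finally, introduce the measures
\[
\nu_{x,y}(\Gamma)=e^{h\cdot(y-x)}\phi(\Gamma)\I_{x,y\in\Gamma},\qquad\nu_{\bx,\by}=\bigotimes_i\nu_{x_i,y_i}.
\]
We claim that
\begin{equation}\label{eq:cov}
e^{kh\cdot\mathsf x_n}\cov_\beta(f,\theta_{\mathsf x_n}g)=\frac1{k!}\sum_{\bx,\by}\nu_{\bx,\by}\bigl[W\langle F_\bx,G_\by\rangle\bigr]+O(e^{-cn}).
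\end{equation}
Indeed, $f$ has mean zero. Let $m$ be the number of clusters meeting both $A$ and $B+\mathsf x_n$. Given the edges and the colors of these $m$ clusters, the two functions are independent. Configurations with $m<k$ contribute nothing, by Lemma~\ref{lem:rep}. Those with $m>k$ have probability $O(e^{-(k+1)\xi(\mathsf x_n)})$, by Lemma~\ref{lem:dom} and the bound $\phi(0\leftrightarrow x)\leq e^{-\xi(x)}$. Up to this error, we may thus sum over the ordered $k$-tuples $\bG$ of such clusters and divide by $k!$. Given $\bG$, the remaining clusters meeting $A$ and those meeting $B+\mathsf x_n$ are independent up to $O(e^{-cn})$, by~\eqref{eq:coupling}. This proves~\eqref{eq:cov}.

\subsection{Coupling with directed random walks}

\subsubsection{The Ornstein--Zernike coupling}\label{sec:OZ}
A \emph{piece} is a finite connected subgraph $\gamma$ with an initial vertex $0$ and a final vertex $X(\gamma)\in\cone$. Pieces are concatenated by translating each initial vertex to the preceding final vertex. The junctions are called \emph{renewal points}.

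We use the following result. It combines the decomposition of~\cite{CIV08}, valid for all $q\geq1$ and $\beta<\betac$ by~\cite{DRT19}, with the decoupling of~\cite[Section~4 and Appendix~C]{OV18}; see also~\cite[Section~2.3.1]{OV19} and~\cite[Section~3]{OV23}. For some $\delta>0$, there are finite nonzero measures $\rho_L$ on pieces contained in $X-\cone$ and $\rho_R$ on pieces contained in $\cone$, and a probability $p$ on pieces contained in $\cone\cap(X-\cone)$ with $X\neq0$, such that:
\begin{enumerate}
\item[P1.] $X$ has exponential tails under the three measures, and its mean under $p$ is parallel to $\uvec$.
\item[P2.] $p(X=e_1)>0$, and $p(X=2e_1\pm e_i)>0$ for $i\geq2$.
\item[P3.] Let $\sfM^{LR}_{x,y}$ be the restriction of $\sum_m\rho_L\otimes p^{\otimes m}\otimes\rho_R$ to sequences leading from $x$ to $y$. Its image under concatenation is within $Ce^{-c|y-x|}$ of $\nu_{x,y}$ in total variation.
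\end{enumerate}
Define $\sfM^L$, $\sfM^R$ and $\sfM^\varnothing$ likewise, keeping only the indicated boundary pieces. Let $Y:\R^d\to\R^D$ be a linear map such that $Y(\uvec)=0$ and $Y(X)$ has covariance $p[X^\parallel]\,\mathrm{Id}$. With $s=(y-x)^\parallel$, the local limit theorem gives the total mass
\begin{equation}\label{eq:green}
\sfM^\varnothing_{x,y}[1]=c_0\,\sfg_s\bigl(Y(y-x)\bigr)+o(s^{-D/2})
\end{equation}
uniformly as $s\to\infty$, for some $c_0>0$. All four masses are $O(s^{-D/2})$. Their sums over the hyperplane $(y-x)^\parallel=s$ have positive finite limits, by the renewal theorem.

Since $W$ is unbounded, we need a pointwise complement to P3.

\begin{lemma}\label{lem:pointwise}
As measures on clusters, $\sfM^L_{x,y}$, $\sfM^R_{x,y}$ and $\sfM^\varnothing_{x,y}$ are at most $C\nu_{x,y}$, and $\sfM^{LR}_{x,y}\leq C(1+|y-x|)\nu_{x,y}$.
\end{lemma}

\begin{proof}
Fix $\Gamma\subset y-\cone$ containing $x$ and $y$. Let $\calE$ be the set of concatenations $\Gamma\circ\Gamma''$ at $y$. For large $s$, the renewal theorem and Lemma~\ref{lem:W}(b) give
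\[
\sum_{z^\parallel=s}\sfM^{LR}_{x,z}(\calE)\geq c\,\sfM^L_{x,y}(\Gamma),\qquad\sum_{z^\parallel=s}\nu_{x,z}(\calE)\leq C\nu_{x,y}(\Gamma).
\]
By P3, the difference of the two sums vanishes as $s\to\infty$. This treats $\sfM^L$, and $\sfM^R$ is symmetric. For $\sfM^\varnothing$, prepend a fixed piece charged by $\rho_L$ and use Lemma~\ref{lem:W}(b). For $\sfM^{LR}$, cut at the last renewal point and use Lemma~\ref{lem:W}(b) again. Given the cluster, this point is determined by its time, which lies in $[x^\parallel,y^\parallel]$.
\end{proof}

Together with P1, this shows that the diameters of the boundary pieces have exponential tails.

When $k=1$, we have $W\equiv1$. By~\eqref{eq:local}, $F_\bx$ and $G_\by$ can then be replaced by functions of the first and last $(\log n)^2$ pieces, whose means converge. The theorem follows from~\eqref{eq:cov}, P3 and~\eqref{eq:green}, and the two-point function shows that $\mathcal B\neq0$. From now on, $k\geq2$.

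\subsubsection{Synchronized random walks}
Consider $k$ independent sequences of pieces. A \emph{common renewal} is a tuple $\bz$ of renewal points, one from each sequence, all with the same time $\bz^\parallel$. Common renewals divide the sequences into \emph{blocks}. The \emph{size} of a block is the largest diameter of its $k$ components.

By P1 and P2, the blocks between successive common renewals are i.i.d., and their size has exponential tails. The initial block also has exponential tails, provided the starting times differ by a bounded amount. The common renewals thus form a random walk $(\mathbf Z_m)$ on $\Z^{1+kD}$, whose law from $\bz$ is denoted by $\p_\bz$.

This walk is strongly aperiodic. Indeed, by P2, it has a step in which all walkers move by $e_1$. It also has steps of duration $2$ in which one or two prescribed walkers make a prescribed transverse unit step. The central limit theorem for the $k$ independent walks shows that the increments of $Y(\mathbf Z_m)\in(\R^D)^k$ are centered, with covariance $\bar\tau\,\mathrm{Id}$, where $\bar\tau$ is the mean duration of a block.

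For $\#\in\{\varnothing,L,R,LR\}$, let $\sfM^\#_{\bx,\by}=\bigotimes_i\sfM^\#_{x_i,y_i}$, and let $\sfM^\#_{\bx,s}$ be its sum over the tuples $\by$ at time $s$. Once the boundary pieces and the final time are given, the number of pieces is determined. Hence these measures are bounded by a constant times the law of initial segments of free walks.

Let $\calD$ be the increasing event that there exist vertex-disjoint paths from $x_i$ to $y_i$ in $\Gamma_i$, $1\leq i\leq k$. It holds whenever $W>0$. Lemmas~\ref{lem:pointwise} and~\ref{lem:dom} and P3 give, for every increasing event $\calE$ and $\#\neq LR$,
\begin{equation}\label{eq:dom}
\sfM^\#_{\bx,\by}[W;\calE]\leq C\nu_{\bx,\by}[W;\calE]\leq C\,\sfM^{LR}_{\bx,\by}(\calE\cap\calD)+\text{error}.
\end{equation}
The error is exponentially small in the duration, even after summation over $\by$ at a given time. For $\#=LR$, the first inequality holds with a polynomial factor.

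A \emph{coincidence} is a common renewal with $z_i=z_{i'}$ for some $i\neq i'$. Every path from $x_i$ to $y_i$ in $\Gamma_i$ visits all the renewal points of $\Gamma_i$. Therefore, \emph{there is no coincidence on $\calD$}.

\subsubsection{Discarding rare events}

\begin{lemma}\label{lem:rare}
Let $a=4d+8$. Suppose that the times within each of the tuples $\bx$, $\by$ differ by a bounded amount, and that the duration lies in $[t_j/2,16t_j]$. Then $\nu_{\bx,\by}[W;I>j^a]$ is negligible. Moreover, $\sfM^\#_{\bx,\by}[W;\calE]$ is negligible for $\calE=\{I>j^a\}$, and for every event $\calE$ on sequences of pieces whose mass is at most $\exp(-j^{a+1})$. The bounds are uniform, and also hold for $\sfM^\#_{\bx,s}$.
\end{lemma}

\begin{proof}
The function $I$ is increasing. By~\eqref{eq:dom}, it suffices to bound the $\sfM^{LR}$-mass of $\{I>j^a\}\cap\calD$. Outside an event of negligible mass, all blocks have size at most $j^2$. Then $I\leq1+Cj^{2d}U$, where $U$ is the number of common renewals at which two walkers are within distance $Cj^2$.

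From such a position, a coincidence occurs $j^4$ steps later with probability at least $cj^{-2D}$, by the local limit theorem. The event that $U>j^{2D+7}$ without any coincidence therefore has mass at most $Ce^{-cj^3}$. This proves the claims on $\{I>j^a\}$. On its complement, $W\leq e^{Cj^a}$, which gives the remaining claim.
\end{proof}

Set $\ell_j=j^{a+2}$. The \emph{$j$th cut} is the first common renewal $\bz$, if any, such that
\begin{equation}\label{eq:cut}
t_j\leq\bz^\parallel\leq t_j+\ell_j^7\qquad\text{and}\qquad\min_{i\neq i'}|z_i-z_{i'}|\geq\ell_j^2.
\end{equation}
From any position, the second condition holds after $C\ell_j^4$ steps with probability at least $1/2$. Hence, with probability at least $1-e^{-c\ell_j}$, all blocks up to time $16t_j$ have size at most $\ell_j$ and the $j$th cut exists. By Lemma~\ref{lem:rare}, we may assume both properties at a negligible cost, even in the presence of $W$.

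\subsection{From one scale to the next}
For large $j$, define the $E$-valued amplitude and the kernel
\begin{align*}
v_j(\bz)&=\sum_{\bx\in A^k}\sfM^L_{\bx,\bz}\bigl[WF_\bx;\ \bz\text{ is the }j\text{th cut}\bigr],\\
\sfK_j(\bz,\bz')&=\sfM^\varnothing_{\bz,\bz'}\bigl[W;\ \bz'\text{ is the }(j+1)\text{th cut}\bigr].
\end{align*}
By~\eqref{eq:equiv}, $v_j$ is \emph{equivariant}: $v_j(\pi\bz)=\pi v_j(\bz)$.

Put $N=N(\lambda)$ if $D\geq2$, and $N=\binom k2$ if $D=1$. For a measure $m$ on $(\R^D)^k$, set
\[
\|m\|=\int(1+|y|)^{N+1}\,|m|(dy).
\]
We use the same notation for measures on tuples at scale $j$, evaluating the weight at $Y_j(\bz)=Y(\bz)/\sqrt{t_j}$. Then
\begin{equation}\label{eq:rec}
\|v_{j+1}-v_j\sfK_j\|\quad\text{is negligible.}
\end{equation}
To see this, discard from $v_{j+1}$ the sequences without a $j$th cut. At that cut, factorize $W$ by Lemma~\ref{lem:W}(c), and truncate the argument of $F_\bx$ by~\eqref{eq:local}. The measure $\sfM^L$ factorizes exactly. The total mass and the weight in the norm are at most polynomial in $t_j$, by~\eqref{eq:dom} and the cone condition.

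We now compare $\sfK_j$ with a Brownian kernel. Let $b=(b_1,\dots,b_k)$ be a standard Brownian motion in $(\R^D)^k$ started at $y$. Let $\sfA_j(y,\cdot)$ be the law of $b(1)/\sqrt2$, with the following killing before time $1$:
\begin{itemize}
\item if $D=1$, when two components meet;
\item if $D=2$, when two components are within distance $t_j^{-1/2}$;
\item if $D\geq3$, none.
\end{itemize}
We call $y$ \emph{$j$-separated} if $|y_i-y_{i'}|\geq j^{-10}$ for all $i\neq i'$, and we put $\epsilon_j=(\log j)^2/j^2$. Lemma~\ref{lem:walk} provides a Markov kernel $\Lambda_j$ that returns to the lattice. It sends $y'\in(\R^D)^k$ to tuples $\bz'$ with $|Y_{j+1}(\bz')-y'|\leq t_j^{-1/10}$.

\begin{proposition}\label{prop:step}
Let $\bz$ satisfy~\eqref{eq:cut} and let $y=Y_j(\bz)$.
\begin{enumerate}
\item[(a)] For every $m\geq0$, $\sum_{\bz'}\sfK_j(\bz,\bz')(1+|Y_{j+1}(\bz')|)^m\leq C_m(1+|y|)^m$.
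\item[(b)] The tuples $\bz'$ for which $Y_{j+1}(\bz')$ is not $(j+1)$-separated have $\sfK_j(\bz,\cdot)$-mass at most $Cj^{-10}$.
\item[(c)] If $y$ is $j$-separated, then $\sfK_j(\bz,\cdot)$ and $(\sfA_j\Lambda_j)(y,\cdot)$ differ by at most $C\epsilon_j$ in total variation.
\end{enumerate}
The same holds if $\sfM^\varnothing$ is replaced by $\rho_L[1]^{-k}\sfM^L$ in the definition of $\sfK_j$.
\end{proposition}

\begin{proof}
Write $t=t_j$ and $\ell=\ell_{j+1}$. Let $\calE$ be an increasing event. Let $\Phi(\bz')$ be either the indicator of the set in (b), or $(1+|Y(\bz'-\bz)|/\sqrt t)^m$. Denote by $\Phi^*$ its maximum over balls of radius $C\ell$. We first show that
\begin{equation}\label{eq:key}
\sum_{\bz'}\Phi(\bz')\,\sfM^\varnothing_{\bz,\bz'}[W;\calE,\ \bz'\text{ is the cut}]\leq C\,\sfM^{LR}_{\bz,2t+\ell}[\Phi^*;\calE\cap\calD]+Ct^{-c}.
\end{equation}

Suppose that the cut occurs by time $2t+\ell$, and continue the sequences independently. With probability at least $c$, they have a common renewal at time $2t+\ell$ exactly. The added parts have diameter at most $C\ell$ and start $\ell^2$ apart, so they are disjoint. By Lemma~\ref{lem:W}(a,c), the extension has weight at least $W/2$. It still belongs to $\calE$, and it determines the original sequences. Thus~\eqref{eq:dom} yields the first term of~\eqref{eq:key}.

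Suppose that the cut occurs later. We may assume that all blocks have size at most $\ell$. Then two clusters come within distance $\ell^2$ at a time in $[2t,2t+\ell]$. This is an increasing event, whose $\sfM^{LR}$-mass is at most $Ct^{-c}$ by Lemma~\ref{lem:walk}(a). Apply~\eqref{eq:dom} and the Cauchy--Schwarz inequality at each of the at most $\ell^7$ possible times of the cut. This yields the second term.

Taking for $\calE$ the full space, we obtain (a) from the moment bounds for independent walks, and (b) from the bound $O(s^{-D/2})$ following~\eqref{eq:green}.

Let $\calN$ be the increasing event that two of the clusters come within distance $\ell^2$. Take $\calE=\calN$ and $\Phi=1$. On $\calN\cap\calD$, if all blocks have size at most $\ell$, there is a close approach in the sense of Appendix~\ref{app} and no coincidence. The first close approach either occurs after time $2t-t^{3/4}$, or is followed by at least $\sqrt t$ steps. By Lemma~\ref{lem:walk}(a,b), the contribution of $\calN$ to $\sfK_j(\bz,\cdot)$ is therefore at most $C\epsilon_j$.

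On $\calN^{\mathrm c}$, $W-1$ is negligible by Lemma~\ref{lem:W}(a), and the cut is the first common renewal at a time at least $2t$. Claim (c) now follows from Lemma~\ref{lem:walk}(c).

Finally, left boundary pieces only add an initial block, which may be assumed to have size at most $\ell$. The proof is then unchanged.
\end{proof}

\subsection{Convergence of the amplitude}
If $D\geq2$, let $\calH$ be the space of equivariant $E$-valued homogeneous polynomials of degree $N$ on $(\R^D)^k$. By Lemma~\ref{lem:rep}, $\calH\neq0$, and no nonzero equivariant polynomial has lower degree. In particular, the elements of $\calH$ are harmonic.

If $D=1$, let $\calH$ consist of the equivariant functions that are equal, on each Weyl chamber, to a constant vector times $\prod_{i<i'}|y_i-y_{i'}|$.

In both cases, for $Q\in\calH$, the function
\begin{equation}\label{eq:uQ}
u_Q(s,y)=s^{-N}Q(y)\,\sfg_s(y)
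\end{equation}
solves the heat equation, with Dirichlet conditions on the walls if $D=1$. Indeed, it equals $Q(-\nabla)\sfg_s$ when $Q$ is a homogeneous harmonic polynomial.

Equip $\calH$ with the scalar product $(H,Q)=\int\langle H,Q\rangle\,\sfg_1$. If $D=2$, define a symmetric operator $V$ on $\calH$ by
\[
(H,VQ)=\sum_{i<i'}\E\bigl[\langle H(G),Q(G)\rangle\bigm|G_i=G_{i'}\bigr].
\]
Otherwise, set $V=0$. Let $\kappa$ be the lowest eigenvalue of $V$, let $\calH_0$ be its eigenspace, and let $\Pi$ be the orthogonal projection on $\calH_0$. Since the forms in~\eqref{eq:kappa} are $\Sym_k$-invariant, $\kappa=\kappa(\lambda)$ when $D=2$. Thus, in all dimensions,
\[
\Xi_\lambda(n)=n^{kD/2+N}(\log n)^{2\kappa}.
\]
Set $w_j=t_j^{-N/2}j^{-\kappa}$.

\begin{proposition}\label{prop:conv}
There exists $Q_f\in\calH_0$ such that
\[
\bigl\|v_j/w_j-(Q_f\sfg_1)\Lambda_{j-1}\bigr\|\longrightarrow0.
\]
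As $f$ ranges over $\calL_\lambda$, the elements $Q_f$ span $\calH_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a recursion in the continuum.}
Let $\sfA=\sfA_j$ if $D\neq2$, and let $\sfA$ be the kernel without killing if $D=2$. Put
\[
\Delta_j(y,\cdot)=\I_{\{y\text{ is }j\text{-separated}\}}\,(\sfA_j-\sfA)(y,\cdot).
\]
Let $\zeta_{j+1}$ be obtained by pushing $v_j$ forward by $Y_j$ and then applying $\sfA_j$. It is an equivariant measure, and $\|\zeta_{j+1}\|\leq C\|v_j\|$.

By H\"older's inequality and Proposition~\ref{prop:step}(a), parts (b) and (c) of that proposition also hold in the weighted norm, with the bound $Cj^{-3/2}(1+|y|)^{N+1}$. Write
\[
\eta_j=j^{-3/2}\bigl(\|v_j\|+\|v_{j-1}\|+w_j\bigr).
\]
By (b) at scale $j-1$ and~\eqref{eq:rec}, the part of $v_j$ that is not $j$-separated has norm $O(\eta_j)$. Applying (a) to this part and (c) to the rest, we get
\begin{equation}\label{eq:lift}
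\|v_{j+1}-\zeta_{j+1}\Lambda_j\|\leq C\eta_j.
\end{equation}
The part of $\zeta_{j+1}$ that is not $(j+1)$-separated also has norm $O(\eta_j)$, since $\sfA_j$ is bounded by a Gaussian kernel. On the remaining part, the displacement caused by $\Lambda_j$ changes $\sfA_{j+1}$ by $O(t_j^{-c})$, by Lemma~\ref{lem:BM}(c). Hence
\begin{equation}\label{eq:zeta}
\|\zeta_{j+2}-\zeta_{j+1}(\sfA+\Delta_{j+1})\|\leq C\eta_j.
\end{equation}

\emph{Step 2: convergence.}
Decompose $\zeta_j/w_j=Q_j\sfg_1+\zeta_j^\perp$, where $Q_j\in\calH$ and $\int\langle H,d\zeta_j^\perp\rangle=0$ for all $H\in\calH$. By Lemma~\ref{lem:BM}(a), $2^{N/2}\sfA$ is a strict contraction on the measures of the second type, for an equivalent norm $\|\cdot\|_*$. Fix a large $j_0$ and put
\[
S_j=1+\max_{j_0-2\leq i\leq j}\|v_i\|/w_i.
\]
For $j\geq j_0$ and some $\vartheta<1$, Lemma~\ref{lem:BM}, \eqref{eq:lift} and~\eqref{eq:zeta} give
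\begin{align}
\|\zeta_{j+1}^\perp\|_*&\leq\vartheta\|\zeta_j^\perp\|_*+Cj^{-3/4}S_j,\label{eq:L1}\\
Q_{j+1}&=\Bigl(1-\frac{V-\kappa}j\Bigr)Q_j+O\bigl(j^{-3/4}\|\zeta_j^\perp\|+j^{-3/2}S_j\bigr),\label{eq:L2}\\
\|v_{j+1}\|/w_{j+1}&\leq C\bigl(|Q_{j+1}|+\|\zeta_{j+1}^\perp\|+j^{-3/2}S_j\bigr).\label{eq:L3}
\end{align}
Iterating~\eqref{eq:L1}, we find $\|\zeta_j^\perp\|\leq C\vartheta^{j-j_0}S_{j_0}+Cj^{-3/4}S_j$. The errors in~\eqref{eq:L2} up to index $j$ therefore sum to at most $Cj_0^{-1/2}S_j$. The operators $1-(V-\kappa)/j$ have norm at most $1$, so~\eqref{eq:L3} yields
\[
S_{j+1}\leq CS_{j_0}+Cj_0^{-1/2}S_j.
\]
If $j_0$ is large enough, it follows that $S_j\leq CS_{j_0}$ for all $j$.

Consequently, $\zeta_j^\perp\to0$ and the errors in~\eqref{eq:L2} are summable. The components of $Q_j$ orthogonal to $\calH_0$ tend to $0$, because $\sum1/j=\infty$. Thus $Q_j$ converges to some $Q_f\in\calH_0$, and
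\begin{equation}\label{eq:stable}
|Q_f-\Pi Q_{j_0}|\leq Cj_0^{-1/2}S_{j_0}.
\end{equation}
The first claim follows from~\eqref{eq:lift}.

\emph{Step 3: the limits span $\calH_0$.}
Let $H\in\calH_0\setminus\{0\}$. Choose $y$ with distinct components such that $\mathbf e=H(y)\neq0$. Choose a tuple $\bx$ at time $t_{j_0-1}$ with $Y_{j_0-1}(\bx)=y+o(1)$ as $j_0\to\infty$. Take $A=\{x_1,\dots,x_k\}$ and
\[
f=\rho_L[1]^{-k}\,e^{-\sum_ih\cdot x_i}\;\mathbf e(\sigma_{x_1},\dots,\sigma_{x_k})\in\calL_\lambda.
\]
Then $F_{\pi\bx}=\rho_L[1]^{-k}\pi\mathbf e$ is constant. There is no error from~\eqref{eq:local}, and~\eqref{eq:rec} holds for $j\geq j_0$ with constants independent of $j_0$.

Set $v_{j_0-1}=\sum_\pi\delta_{\pi\bx}\,\pi\mathbf e$ and $v_{j_0-2}=0$. By the last assertion of Proposition~\ref{prop:step}, the estimates~\eqref{eq:lift} and~\eqref{eq:zeta} hold for $j\geq j_0-1$, again with uniform constants. Now $w_{j_0}S_{j_0}\leq C$, while
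\[
w_{j_0}(H,Q_{j_0})=\int\langle H,d\zeta_{j_0}\rangle=2^{-N/2}\,k!\,|\mathbf e|^2+o(1).
\]
By~\eqref{eq:stable}, $(H,Q_f)\neq0$ when $j_0$ is large. Hence no nonzero element of $\calH_0$ is orthogonal to all the $Q_f$.
\end{proof}

\subsection{Joining the two ends}
Let $T=\mathsf x_n^\parallel$, and choose $j$ with $4t_j\leq T<8t_j$. Reading the sequences backwards from $\mathsf x_n$, we define a right cut and an amplitude $v_j'$ from $G_\by$ and $\sfM^R$. Proposition~\ref{prop:conv} applies to $v_j'$. We call its limit $Q_g'$, expressed in the same coordinates $Y$. Note that $Y(\mathsf x_n)=O(1)$ and that $\calH_0$ is preserved by $y\mapsto-y$.

We may replace $\nu$ by $\sfM^{LR}$ in~\eqref{eq:cov}. On $\{I\leq j^a\}$ this follows from P3, and the complement is negligible by Lemma~\ref{lem:rare}. Factorizing at the two cuts, as for~\eqref{eq:rec}, we obtain, up to a negligible error,
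\begin{equation}\label{eq:glue}
k!\,e^{kh\cdot\mathsf x_n}\cov_\beta(f,\theta_{\mathsf x_n}g)=\sum_{\bz,\bz'}\langle v_j(\bz),v_j'(\bz')\rangle\,\sfM^\varnothing_{\bz,\bz'}[W].
\end{equation}
By~\eqref{eq:dom}, the last factor is $O(T^{-kD/2})$ for all $\bz,\bz'$.

Let $\mathsf p_s$ be the heat kernel on $(\R^D)^k$, killed on the walls if $D=1$. We claim that
\begin{equation}\label{eq:middle}
\sfM^\varnothing_{\bz,\bz'}[W]=c_0^k\,\mathsf p_{T-2t_j}\bigl(Y(\bz),Y(\bz')\bigr)+o(T^{-kD/2}),
\end{equation}
uniformly for $Y_j(\bz)$ and $Y_j(\bz')$ in a compact set of points with distinct components.

The contribution of $\calN$ is at most $C\sfM^{LR}_{\bz,\bz'}(\calN\cap\calD)$, up to a negligible error. Suppose that a close approach occurs in the first half of the time interval. On $\calD$, the event of Lemma~\ref{lem:walk}(b) is then realized within the first two thirds, and the remaining parts have mass $O(T^{-kD/2})$. The second half is treated by reversing time. Hence $\calN$ contributes $O(\epsilon_jT^{-kD/2})$.

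On $\calN^{\mathrm c}$, we may replace $W$ by $1$. The local limit theorem and Donsker's theorem imply that the $k$ rescaled bridges converge to independent Brownian bridges. If $D\geq2$, these almost surely stay apart. If $D=1$, they almost surely either stay apart or cross strictly, and a crossing with small blocks forces $\calN$. Together with~\eqref{eq:green}, this proves~\eqref{eq:middle}.

By Proposition~\ref{prop:conv} and dominated convergence, we may now replace the two amplitudes in~\eqref{eq:glue} by the densities $j^{-\kappa}u_{Q_f}(t_j,\cdot)$ and $j^{-\kappa}u_{Q_g'}(t_j,\cdot)$, and the last factor by its Brownian approximation. The error is $o(w_j^2T^{-kD/2})=o(1/\Xi_\lambda(n))$. By~\eqref{eq:uQ}, the semigroup property and homogeneity, the result is
\[
c_0^k\,j^{-2\kappa}\int\bigl\langle u_{Q_f}(T/2,y),u_{Q_g'}(T/2,y)\bigr\rangle\,dy=c_2\,\frac{(Q_f,Q_g')}{T^{kD/2+N}\,j^{2\kappa}},
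\]
where $c_2>0$ does not depend on $f$, $g$ or $n$.

Since $T\sim u_1n$ and $j\sim\log_2n$, the asymptotic formula holds with $\mathcal B(f,g)$ equal to a fixed positive multiple of $(Q_f,Q_g')$. The form $\mathcal B$ is bilinear, as a limit of bilinear forms. Both families $Q_f$ and $Q_g'$ span $\calH_0$, so its rank is $\dim\calH_0\geq1$.\qed

\section{Proof of Theorem~\ref{thm:neutral}}

We take $\beta=1$. Represent the colors by vectors $s_x\in\R^{q-1}$ with $s_x\cdot s_y=q\I_{\sigma_x=\sigma_y}-1$. For a finite-range Potts chain on $\Z$, write $\phi_0$ for the random-cluster measure and $\cov_0$, $\var_0$ for the covariance and variance. Put $G_{xy}=\phi_0(x\leftrightarrow y)$ and $\chi=\sum_yG_{0y}$.

\subsection{A chain that violates the Gaussian inequality}

\begin{lemma}\label{lem:chain}
Let $q\geq3$. There exist a ferromagnetic finite-range chain, with $J_1>0$ and $\sum_xJ_x<2$, and a function $f=\sum_{x,y}a_{xy}\,s_x\cdot s_y$, with finitely many nonzero coefficients, such that
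\begin{equation}\label{eq:anti}
\var_0(f)>2(q-1)\chi^2\sum_{x,y}a_{xy}^2.
\end{equation}
If $q\geq7$, the chain can be taken nearest-neighbor.
\end{lemma}

\begin{proof}
For a nearest-neighbor chain with $G_{01}=\rho$, take $a_{01}=a_{10}=1$. Then~\eqref{eq:anti} reads
\[
(1+(q-1)\rho)(1-\rho)>\Bigl(\frac{1+\rho}{1-\rho}\Bigr)^2,
\]
which holds for small $\rho$ if $q\geq7$.

In general, take $J_x=K/(2R)$ for $1\leq|x|\leq R$, with $K=7/4$. Let $P_R(\mathbf h)$ be the pressure in a field $\mathbf h\in\R^{q-1}$. We show that $\Delta^2P_R(0)>0$ for large $R$, where $\Delta$ is the Laplacian.

By the Lebowitz--Penrose theorem~\cite{LP66} (see~\cite{GM07} for the Potts model), $P_R$ converges to
\[
P(\mathbf h)=\sup_m\Bigl(\mathbf h\cdot m+\frac K{2q}|m|^2-\E\bigl[(1+m\cdot s)\log(1+m\cdot s)\bigr]\Bigr),
\]
where $s$ is a uniform color. The function being maximized is strictly concave, since $K<2$. With $\chi_*=(1-K/q)^{-1}$, the quartic term in the Taylor expansion of $P$ is
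\[
\chi_*^4\Bigl(-\frac1{12}\E(\mathbf h\cdot s)^4+\frac{\chi_*}8\bigl(\E(\mathbf h\cdot s)^4-|\mathbf h|^4\bigr)\Bigr).
\]
We have $\Delta^2(\mathbf h\cdot s)^4=24(q-1)^2$ and $\Delta^2|\mathbf h|^4=8(q-1)(q+1)$. Therefore
\[
\Delta^2P(0)=2(q-1)\chi_*^4\bigl((q-2)\chi_*-(q-1)\bigr).
\]
This is positive, because $K>q/(q-1)$.

To pass to the limit in the derivatives, we prove analyticity uniformly in $R$. We use the recursion of~\cite{GK12} with complex parameters, in the spirit of~\cite{LSS19}. For large $R$, $\sum_yv_{xy}\leq K'=15/8$. Consider a finite set of vertices, with arbitrary fields $h_x\in\mathbb C^q$ whose imaginary parts are at most $\eta$. We claim that, for suitable small $\eta$ and $\eta'$, the partition function does not vanish, and each one-site marginal is within $\eta'$ of its value for the fields $\operatorname{Re}h_x$.

We argue by induction on the number of vertices. The partition function restricted to $\sigma_x=a$, divided by the partition function without $x$, equals
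\[
e^{h_x(a)}\prod_{y}\bigl(1+v_{xy}\,\mu^{a,y}(\sigma_y=a)\bigr).
\]
Here $\mu^{a,y}$ is the measure without $x$, with the real field $J_{y'-x}$ added to color $a$ at each $y'<y$. By induction, the logarithm of this quantity differs from its real counterpart by at most $\eta+K'\eta'(1+O(\eta'))$. In particular, the sum over $a$ does not vanish. At real points, the derivative of $(z_a)\mapsto(e^{z_a}/\sum_be^{z_b})$ has norm at most $1/2$ in $\ell^\infty$, and its second derivatives are uniformly bounded nearby. The marginals at $x$ thus change by at most
\[
\bigl(\tfrac12+O(\eta')\bigr)(\eta+K'\eta')\leq\eta',
\]
provided $\eta\ll\eta'\ll1$. This proves the claim. By Vitali's theorem, $\Delta^2P_R(0)\to\Delta^2P(0)$.

Fix $R$ with $\Delta^2P_R(0)>0$. The cumulant expansion reads
\[
\cov_0(s_x\cdot s_y,s_z\cdot s_w)=(q-1)(G_{xz}G_{yw}+G_{xw}G_{yz})+U_{xyzw},
\]
where $U$ decays exponentially and $\sum_{y,z,w}U_{0yzw}=\Delta^2P_R(0)$. Take a smooth, compactly supported $\alpha\neq0$, and put $\alpha_x=\alpha(x/L)$ and $a_{xy}=\alpha_x\alpha_y$. Since $G$ is symmetric,
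\[
\sum_{x,y}\alpha_xG_{xy}\alpha_y=\chi\sum_x\alpha_x^2+O(1/L).
\]
It follows that
\[
\var_0(f)=2(q-1)\chi^2\sum_{x,y}a_{xy}^2+L\Bigl(\Delta^2P_R(0)\int\alpha^4+o(1)\Bigr),
\]
and~\eqref{eq:anti} holds for large $L$.
\end{proof}

\subsection{Weakly coupled chains}
Place a copy of this chain on each line of $\Z^d$ parallel to $e_2$, with $f$ on the line through $0$. Add the couplings $J_{\pm e_i}=\varepsilon$ for $i\neq2$, and call the corresponding edges \emph{legs}. Put $v=e^\varepsilon-1$ and $\tau=v/(v+q)$, so that a leg has Boltzmann weight proportional to $1+\tau\,s_x\cdot s_y$.

Changing $\sigma_y$ changes the conditional law of $\sigma_x$ by at most $J_{y-x}/2$ in total variation. For small $\varepsilon$, Dobrushin's condition therefore holds strictly. In particular, $\betac>1$, and local expectations are analytic in $\tau$ near $0$, as uniform limits of their finite-volume versions~\cite{DS87}.

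\subsubsection{Upper bound on the two-point function}
If $0\leftrightarrow x$, there are distinct clusters $\Gamma_0\ni0,\dots,\Gamma_m\ni x$ of the configuration without legs, such that consecutive ones are joined by an open leg. Fix these clusters and these $m$ legs. Compare each compatible configuration with the one obtained by closing all edges that touch $\bigcup_l\Gamma_l$. Each of the $m$ legs contributes a factor $v/q$, and the sum over the state of any other leg contributes at most $1+v$. Moreover, $\phi$ dominates the measure of independent chains, still denoted by $\phi_0$. By~\eqref{eq:weight}, the probability in question is at most
\[
(v/q)^m\,\phi_0(\Gamma_0,\dots,\Gamma_m\text{ are distinct clusters})\prod_l(1+v)^{2d|\Gamma_l|}.
\]
Sum over the clusters using Lemma~\ref{lem:dom} for $\phi_0$, and then over the legs. With $\chi_v=\phi_0\bigl[|\Gamma_0|(1+v)^{2d|\Gamma_0|}\bigr]$, we obtain
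\[
\sum_xe^{\vartheta x^\parallel}\phi(0\leftrightarrow x)\leq\chi_v\sum_{m\geq0}\Bigl(\frac{v\chi_v}q\bigl(e^\vartheta+e^{-\vartheta}+2d-4\bigr)\Bigr)^m.
\]
Clusters of the chain have exponential tails, so $\chi_v\to\chi$ as $\varepsilon\to0$. Hence
\begin{equation}\label{eq:xi}
e^{-\xi(e_1)}\leq(1+o(1))\,\tau\chi.
\end{equation}

\subsubsection{Lower bound on the neutral correlation}
Let $\mathsf c(n)=\cov_\beta(f,\theta_{ne_1}f)$. Only nearest-neighbor edges join different hyperplanes orthogonal to $e_1$. The measure is thus reflection positive with respect to these hyperplanes and to those halfway between them~\cite{FILS78}. It follows that $(\mathsf c(n))_{n\geq0}$ is the moment sequence of a positive measure on $[0,1]$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\mathsf c(n)\geq\mathsf c(0)\bigl(\mathsf c(1)/\mathsf c(0)\bigr)^n.
\end{equation}

Expand $\mathsf c(1)$ in powers of $\tau$. By color symmetry, a term vanishes if some chain carries exactly one endpoint of a leg. The first nonzero terms therefore come from two legs joining the chains of $f$ and $\theta_{e_1}f$. By Schur's lemma,
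\[
\cov_0(f,s_x\otimes s_y)=\frac{\cov_0(f,s_x\cdot s_y)}{q-1}\,\mathrm{Id}.
\]
Using the Cauchy--Schwarz inequality, we deduce that
\[
\mathsf c(1)=\frac{\tau^2}{2(q-1)}\sum_{x,y}\cov_0(f,s_x\cdot s_y)^2+O(\tau^3)\geq\frac{\tau^2\,\var_0(f)^2}{2(q-1)\sum_{x,y}a_{xy}^2}+O(\tau^3).
\]
Also, $\mathsf c(0)\to\var_0(f)$. By~\eqref{eq:anti} and~\eqref{eq:xi}, $\mathsf c(1)/\mathsf c(0)>e^{-2\xi(e_1)}$ for small $\varepsilon>0$. The theorem now follows from~\eqref{eq:jensen}.\qed

\appendix

\section{Random walk estimates}\label{app}

We keep the notations of Section~2 and write $t=t_j$, $\ell=\ell_{j+1}$. A \emph{close approach} is a common renewal at which two walkers are within distance $C_0\ell^2$. By the cone condition, we can choose $C_0$ so that, when all blocks have size at most $\ell$, every realization of $\calN$ is accompanied by a close approach within time $C_0\ell^2$.

We use two classical facts. First, by the multidimensional Koml\'os--Major--Tusn\'ady theorem~\cite{Z98}, the walk can be coupled with a Brownian motion $b$ started at $Y_j(\mathbf Z_0)$ so that, outside an event of negligible probability,
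\begin{equation}\label{eq:KMT}
\max_{m\leq16t}\ \sup_{m\leq s\leq m+1}\bigl|Y(\mathbf Z_m)-\sqrt t\,b(s\bar\tau/t)\bigr|\leq\ell.
\end{equation}
Second, consider a symmetric irreducible walk on $\Z^D$ with exponential tails, started within distance $r\geq2$ of the origin. It avoids the origin for $m$ steps with probability at most
\begin{equation}\label{eq:avoid}
Cr/\sqrt m\quad\text{if }D=1,\qquad C\log r/\log m\quad\text{if }D=2.
\end{equation}
This follows from the asymptotics of the potential kernel; see~\cite{LL10}, which also contains the local limit estimates used below. The same bounds hold for a Brownian motion avoiding the origin if $D=1$, or the unit disc if $D=2$.

\subsection*{Hitting a small disc}
Let $\varsigma$ be the time at which a planar Brownian motion hits the centered disc of radius $\rho$, where $\log(1/\rho^2)=j\log2+O(\log j)$. Uniformly for $|w|\geq j^{-20}$ and bounded $s$,
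\begin{equation}\label{eq:hit}
\p_w(\varsigma\leq s)=\frac{2\pi}{j\log2}\int_0^s\sfg_u(w)\,du+O(\epsilon_j)=O\Bigl(\frac{\log j}j\Bigr).
\end{equation}
Indeed, the mean time spent in the disc before time $s$ is $\pi\rho^2\bigl(\int_0^s\sfg_u(w)\,du+O(j^{-10})\bigr)$. This remains true for the time spent before $s+j^{-50}$, because $\sfg_u(w)\leq Cj^{40}$. Starting from the circle, the mean time spent in the disc during a period of length between $j^{-50}$ and $C$ is $\frac12\rho^2(j\log2+O(\log j))$. The strong Markov property at $\varsigma$, applied with the horizons $s$ and $s+j^{-50}$, gives the lower and the upper bound in~\eqref{eq:hit}.

\subsection*{Independent walks}

\begin{lemma}\label{lem:walk}
Let $t\leq\bz^\parallel\leq t+2\ell^7$ and $y=Y_j(\bz)$. In \textup{(b)} and \textup{(c)}, assume also that $|y_i-y_{i'}|\geq j^{-10}/2$ for $i\neq i'$.
\begin{enumerate}
\item[(a)] The $\p_\bz$-probability of a close approach at a time within $2t^{3/4}$ of $2t$ is at most $Ct^{-c}$.
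\item[(b)] With $\p_\bz$-probability at most $C\epsilon_j$, the first close approach occurs before time $16t$ and no coincidence occurs in the next $\sqrt t$ steps.
\item[(c)] Stop the walks at the first common renewal $\mathbf Z^+$ whose time is at least $2t$. There is a Markov kernel $\Lambda_j$, independent of $\bz$, such that $\p_\bz(\calN^{\mathrm c},\mathbf Z^+\in\cdot)$ and $(\sfA_j\Lambda_j)(y,\cdot)$ differ by at most $C\epsilon_j$ in total variation. Moreover, $\Lambda_j(y',\cdot)$ is carried by $\{\bz':|Y_{j+1}(\bz')-y'|\leq t^{-1/10}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At the beginning of the interval, all mutual distances exceed $t^{0.45}$ with probability $1-O(t^{-c})$, by the local limit theorem. During the interval, each distance changes by at most $t^{0.4}$, except with negligible probability.

(b) If $D\geq3$, a close approach has probability $O(t^{-c})$, by~\eqref{eq:KMT} and the formula for the probability that Brownian motion hits a ball. If $D\leq2$, apply~\eqref{eq:avoid} to the difference of the two walkers after the first close approach. This gives $O(t^{-c})$ if $D=1$. It gives $O(\log j/j)$ if $D=2$, in which case the close approach itself has probability $O(\log j/j)$, by~\eqref{eq:KMT} and~\eqref{eq:hit}.

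(c) Let $t^*=2t-\lfloor t^{3/4}\rfloor$. Given $y'$, start the walk from a tuple at time $t^*$ whose image under $Y_{j+1}$ is closest to $y'$. Let $\Lambda_j(y',\cdot)$ be the resulting law of $\mathbf Z^+$, conditioned on the stated support property. That property fails with negligible probability.

Under $\p_\bz$, let $\mathbf Z^*$ be the first common renewal after time $t^*$. By (a), we may ignore the constraint $\calN^{\mathrm c}$ after $\mathbf Z^*$. Put $s^*=1-t^{-1/4}$. Outside an event of negligible probability, the index of $\mathbf Z^*$ is $s^*t/\bar\tau+O(\ell\sqrt t)$. By~\eqref{eq:KMT}, $\mathbf Z^*$ then lies within distance $t^{0.3}$ of the starting tuple associated with $y'=b(s^*)/\sqrt2$. By the local limit theorem, walks from these two points can be coupled within $ct^{3/4}$ steps, hence before time $2t$, with probability $1-O(t^{-c})$.

By~\eqref{eq:KMT}, the absence of $\calN$ before $\mathbf Z^*$ agrees with the survival of $b$ until $s^*$, unless one of two events occurs. Either two components of $b$ come within distance $C\ell^2/\sqrt t$ at a time in $[s^*-t^{-1/4},1]$, or they do so earlier and $b$ survives for a further time $t^{-1/2}$. These events have probability $O(\epsilon_j)$, by the proofs of (a) and (b).

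It remains to replace the killed law of $b(s^*)$ by that of $b(1)$. Suppress the killing after time $1-t^{-1/8}$ in both, which costs $O(t^{-c})$ as in (a). The two remaining Gaussian increments have variances whose ratio is $1+O(t^{-1/8})$. Their laws therefore differ by $O(t^{-1/8})$.
\end{proof}

\subsection*{The Brownian kernels}

\begin{lemma}\label{lem:BM}
\begin{enumerate}
\item[(a)] For $H,Q\in\calH$, we have $\sfA H=2^{-N/2}H$ and $(Q\sfg_1)\sfA=2^{-N/2}Q\sfg_1$. If $m$ is equivariant and $\int\langle H,dm\rangle=0$ for all $H\in\calH$, then
\[
\|m\sfA^n\|\leq C\,2^{-n(N+1)/2}\|m\|.
\]
\item[(b)] $\|m\Delta_j\|\leq Cj^{-3/4}\|m\|$ for every $m$. Moreover, for $H,Q\in\calH$,
\[
\int\bigl\langle H,d\bigl((Q\sfg_1)\Delta_j\bigr)\bigr\rangle=-2^{-N/2}\,\frac{(H,VQ)}j+O(j^{-3/2}).
\]
\item[(c)] If $y$ is $j$-separated and $|y-y'|\leq2t^{-1/10}$, then
\[
\|\sfA_j(y,\cdot)-\sfA_j(y',\cdot)\|\leq Ct^{-c}(1+|y|)^{N+1}.
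\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The two identities follow from harmonicity, homogeneity and~\eqref{eq:uQ}.

Let $D\geq2$, $n\geq1$ and $\varepsilon=2^{-n/2}$. The kernel $\sfA^n(y,\cdot)$ has density $\sfg_{1-\varepsilon^2}(\cdot-\varepsilon y)$. Expand it to order $N$ in $\varepsilon y$. The remainder has norm at most $C|\varepsilon y|^{N+1}$, whether $|\varepsilon y|\leq1$ or not. The terms of degree less than $N$ integrate to $0$ against $m$, by Schur's lemma and the definition of $N$. The term of degree $N$ integrates to $\varepsilon^N\tilde Q(-\nabla)\sfg_{1-\varepsilon^2}$, where
\[
\tilde Q(z)=\frac1{N!}\int(y\cdot z)^N\,m(dy)
\]
belongs to $\calH$. Thus $m\sfA^n=\varepsilon^N\tilde Q\sfg_1+O(\varepsilon^{N+1}\|m\|)$. Integrating against $\tilde Q$ and letting $n\to\infty$ shows that $\tilde Q=0$.

If $D=1$, restrict $m$ to one chamber and extend it antisymmetrically. By the reflection principle, this extension evolves without killing. The same argument applies, since the Vandermonde determinant is the antisymmetric polynomial of lowest degree.

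(b) Only the case $D=2$ needs a proof. The first bound follows from~\eqref{eq:hit} and H\"older's inequality.

Let $y$ be $j$-separated. For a pair $i<i'$, put $w=(b_i-b_{i'})/\sqrt2$, and let $\varsigma$ be the time at which this pair causes killing. The components of $b$ orthogonal to $w$ are independent of $\varsigma$, and $\varsigma\geq j^{-30}$ except with negligible probability. The event that $\varsigma\leq1$ and another pair is within distance $2j^{-20}$ at time $\varsigma$ therefore has probability $O(j^{-10})$. By~\eqref{eq:hit}, the probability that two different pairs reach the killing distance is $O(\epsilon_j)$. We may thus add the contributions of the pairs, with an error $O(j^{-3/2})(1+|y|)^N$.

Fix one pair, and let $\mathcal W$ be the subspace $\{y'_i=y'_{i'}\}$. By optional stopping,
\[
\E_y\bigl[H(b(1)/\sqrt2);\varsigma\leq1\bigr]=2^{-N/2}\,\E_y\bigl[H(b(\varsigma));\varsigma\leq1\bigr].
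\]
Replace $b(\varsigma)$ by its projection on $\mathcal W$, which lies within distance $t^{-1/2}$. The conditional mean of $H$ given $\varsigma$ is then a polynomial in $\varsigma$. Integrating by parts and using~\eqref{eq:hit}, we get
\[
\E_y\bigl[H(b(\varsigma));\varsigma\leq1\bigr]=\frac{2\pi}{j\log2}\int_0^1\!du\int_{\mathcal W}\sfg_u(y'-y)H(y')\,dy'+O(\epsilon_j)(1+|y|)^N.
\]
Now integrate against $Q(y)\sfg_1(y)$. The double integral has only a logarithmic singularity in $y$, so the restriction to separated $y$ can be dropped at a cost $O(j^{-10})$. By~\eqref{eq:uQ} and scaling, the main term becomes
\[
\frac{2\pi}{j\log2}\int_0^1\!du\int_{\mathcal W}\langle H,u_Q(1+u,\cdot)\rangle=\frac{\E[\langle H(G),Q(G)\rangle\mid G_i=G_{i'}]}{j\log2}\int_0^1\frac{du}{1+u}.
\]
The last integral equals $\log2$. Summing over the pairs proves the claim.

(c) Couple the two Brownian motions by reflection. With probability $1-O(j^{10}|y-y'|)$, they meet before time $1$ and before either has moved by $j^{-10}/10$, hence before any killing. H\"older's inequality gives the weighted bound.
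\end{proof}

\end{document}
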